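\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[bibliography=common]{apxproof}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheoremrep{theorem}{Theorem}
\newtheoremrep{proposition}[theorem]{Proposition}
\newtheoremrep{lemma}[theorem]{Lemma}
\newtheoremrep{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}_{+}}
\newcommand{\beh}[1]{\llbracket #1 \rrbracket}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eoc}{{\dashv}}
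\newcommand{\reset}{\mathsf{r}}

\title{Polyhedral Invariants and Hidden Markov Realisations\\ Are Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  It is undecidable whether a program with linear assignments has a convex polyhedral inductive invariant, even for one fixed loop with two assignments and no guards.
  It is also undecidable whether a binary stationary process of finite rank is hidden Markov, and whether a $\Z$-rational series is $\N$-rational.
  The three results come from one construction, which combines simulations between loops with the lockstep product of a program with itself.
\end{abstract}

\section{Introduction}

\paragraph{Loop invariants}
A loop is proved safe by an \emph{invariant}: a set of states that contains the initial state, is preserved by the body, and satisfies the postcondition.
Since the work of Cousot and Halbwachs~\cite{CH78}, static analysers have looked for invariants among convex polyhedra, guided by heuristics.
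Monniaux~\cite{Mon19} asked whether heuristics can be avoided: is there an algorithm that decides whether a program with linear tests and linear assignments has a convex polyhedral invariant?
The question already arises for programs of the shape
\begin{equation}\label{eq:program}
  v \leftarrow x\,;\quad
  \mathsf{while}\ {\ast}\ \mathsf{do}\ \bigl(v \leftarrow vA_0\ \ \mathsf{or}\ \ v \leftarrow vA_1\bigr)\,;\quad
  \mathsf{assert}\ vy \geq 0,
\end{equation}
where $x$ and $y$ are integer vectors, $A_0$ and $A_1$ are integer matrices, and all choices are nondeterministic.

Safety of~\eqref{eq:program} is undecidable~\cite{SS78}, but this does not answer the question.
A safe program may have no polyhedral invariant.
Moreover, safety is refuted by a finite witness, while the existence of a polyhedral invariant is confirmed by one, so the usual reductions point in the wrong direction.
Undecidability is known when a quadratic guard is allowed~\cite{Mon19}, and when invariants may be finite unions of polyhedra~\cite{FLOOPW19}.
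Both papers leave open the case of convex polyhedra and linear programs.

\paragraph{Positive realisations}
The same question has an older history under other names.
The finite-dimensional distributions of a hidden Markov process are computed by products of nonnegative matrices.
Some processes are computed by products of matrices, but not by products of nonnegative ones~\cite{FR68}.
The \emph{realisation problem}, which goes back to the 1950s~\cite{BK57,Gil59}, asks to recognise the hidden Markov processes among all processes computed by matrices.
Heller~\cite{Hel65} characterised them by the existence of an invariant polyhedral cone.
His criterion gives no bound on the number of generators of the cone, so it is not an algorithm~\cite{Vid11}.

In automata theory, one asks whether an automaton with integer weights is equivalent to one with weights in $\N$.
This is decidable over one letter~\cite{Soi76,SS78}, and for commutative series of polynomial growth~\cite{Lop25}.
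To our knowledge, the general cases of all three questions were open.
We show that all three are undecidable.

\paragraph{Uniformity and products}
Bonchi, Di Lavore, Rom\'an and Staton~\cite{BDRS25} obtain the rules of program logics from two pieces of structure.
First, loops are \emph{uniform}: a morphism that relates two loop bodies, exactly or up to an inequality, also relates the two loops.
Reasoning by invariants is an instance of this principle.
Second, programs have a \emph{tensor product} that distributes over case distinctions.
This gives the rules for running two programs in lockstep.

Both ideas have counterparts for matrices.
In the language of uniformity, a polyhedral invariant is a morphism from a loop with nonnegative entries, which identifies the three questions above.
The tensor product then removes the obstacle of convexity.
An argument by cases, such as ``the output is at least $\delta$ or at most $-\delta$'', is not convex.
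For two copies of the program in lockstep, however, the statement ``both copies are in the same case'' gives a convex invariant of the tensor product, on which the output is at least $\delta^2$.

\paragraph{Halting as a margin}
A classical encoding turns a Turing machine into a loop whose output stays away from zero exactly when the machine halts.
We square this loop and use its output as \emph{credit} for a second loop, the \emph{payload}, which is safe but has no polyhedral invariant.
Any fixed positive credit is enough to give the payload a polyhedral invariant.
If the machine runs forever, the credit comes arbitrarily close to zero, and an invariant of the whole program would yield an invariant of the bare payload.

\subsection{Contributions and synopsis}
Section~\ref{sec:loops} presents linear loops, relates their invariants to uniformity, and shows that products make case distinctions convex (Proposition~\ref{prop:diagonal}).
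Section~\ref{sec:margin} expresses halting as a margin.
Section~\ref{sec:main} proves the main result (Theorem~\ref{thm:main}).
It gives one program of shape~\eqref{eq:program} and a computable family of initial vectors, all of them safe.
For the vectors that encode halting computations, there is a rational polyhedral invariant.
For the others, there is no semialgebraic invariant, nor one definable in any o-minimal structure.

Section~\ref{sec:consequences} derives undecidability of the existence of polyhedral invariants (Corollary~\ref{cor:invariants}), of $\N$-rationality (Corollary~\ref{cor:series}), and of classical and quantum realisability of stationary processes (Theorem~\ref{thm:processes}).
It also shows that one cannot decide whether a true inequality between two loops is provable by posetal uniformity (Theorem~\ref{thm:posetal}).

\subsection{Related work}

\paragraph{Existence of invariants}
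The strongest affine invariants~\cite{Kar76} and the strongest algebraic invariants~\cite{HOPW23} of affine programs are computable.
For polyhedra with a given number of faces, existence reduces to the theory of the reals~\cite{CSS03}.
O-minimal invariants have been studied for loops with a single command~\cite{ACOW22}.
Monniaux's reduction~\cite{Mon19} keeps the reachable states on a parabola by means of a quadratic guard; our payloads also move on a parabola, but need no guard.

The closest work is that of Fijalkow, Lefaucheux, Ohlmann, Ouaknine, Pouly and Worrell~\cite{FLOOPW19}.
They reduce the infinite Post correspondence problem to the existence of semilinear invariants for unguarded affine programs.
We start from the same problem.
Their invariants make essential use of unions, and the steps that we add are the passage to a convex invariant and the payload.

\paragraph{Positive realisations}
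The correspondence between invariant cones and nonnegative realisations is due to Heller~\cite{Hel65}, and its integer version to Fliess~\cite{Fli75}; see also~\cite{BR11}.
It is undecidable whether given matrices define a probability distribution at all~\cite{DE08}.
Our instances always define one, so that result does not apply to them.
Karhum\"aki~\cite{Kar77} and Lopez~\cite{Lop25} study $\N$-rationality in the commutative case.
Monr\`as and Winter~\cite{MW16} formulate the quantum realisation problem.
Fanizza, Lumbreras and Winter~\cite{FLW24} construct processes of finite rank with no quantum realisation, using the fact that quantum models have semialgebraic invariants; we use the same fact.

\paragraph{Simulations, products and margins}
For weighted automata, uniformity appears as conjugacy~\cite{BLS06}, and its posetal version as simulation by matrices~\cite{UH17}.
Product programs are a standard tool of relational verification~\cite{BCK11}, and squaring a series is a standard step in undecidability proofs~\cite{SS78}.
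The encoding of halting as a margin comes from the study of isolated cut points of probabilistic automata~\cite{BMT77,BC03}.
Approximating the reachable states of a stable system by invariant polytopes is a familiar technique in control theory~\cite{BM15}.
We prove the forms of these results that we need.

\section{Linear loops}\label{sec:loops}

We fix the programs and their invariants, and then present two tools that resemble the two principles of~\cite{BDRS25}.
No category theory is needed to check the proofs.

\subsection{Loops and invariants}

\begin{example}\label{ex:counter}
  A program can maintain the triple $(1,n,n^2)$, for an integer counter $n$, by the two linear commands
  \[ (s_0,s_1,s_2)\, G_{\pm} = (s_0,\ s_1 \pm s_0,\ s_2 \pm 2s_1 + s_0). \]
  Starting from $(1,0,0)$, it satisfies the assertions $s_2 \geq 0$ and $s_2 - s_1 \geq 0$, because $n^2$ and $n(n-1)$ are nonnegative on the integers.
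  Neither assertion has a polyhedral proof (Lemma~\ref{lem:payloads}).
\end{example}

\begin{definition}
  A \emph{loop} of dimension $d$ over a finite alphabet $\Sigma$ is a triple $L = (x,(A_a)_{a \in \Sigma},y)$ of an \emph{initial} row vector $x \in \R^d$, matrices $A_a \in \R^{d \times d}$ called \emph{commands}, and an \emph{output} column vector $y \in \R^d$.
  For a word $w = a_1 \cdots a_n$, write $A_w = A_{a_1} \cdots A_{a_n}$.
  The vectors $xA_w$ are the \emph{reachable states}, and the \emph{behaviour} of $L$ is the series $\beh{L}(w) = xA_wy$.
  The loop is \emph{safe} if its behaviour is nonnegative.
\end{definition}

A loop is \emph{integer}, \emph{rational} or \emph{positive} if its entries lie in $\Z$, in $\Q$ or in $\Rp = [0,\infty)$, respectively.
A series is \emph{$R$-rational} if it is the behaviour of a loop with entries in $R$.

\begin{definition}
  An \emph{invariant} of $L$ is a set $I \subseteq \R^d$ such that $x \in I$, $IA_a \subseteq I$ for all $a \in \Sigma$, and $vy \geq 0$ for all $v \in I$.
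  An \emph{invariant cone} is an invariant that is a closed convex cone.
\end{definition}

\begin{remark}[Classes of sets]
  A \emph{polyhedron} is the solution set of finitely many strict or non-strict linear inequalities.
  A cone is \emph{polyhedral} if it is finitely generated, and \emph{rational polyhedral} if the generators can be chosen rational.
  We use the theorems of Minkowski--Weyl, Carath\'eodory and Gordan in their usual forms~\cite{Sch86}.

  A set is \emph{tame} if it is definable, with parameters, in some o-minimal expansion of the real field~\cite{vdD98}.
  Semialgebraic sets are tame.
  A set defined by a first-order formula from a tame set and the field operations is tame, and $\Z \subseteq \R$ is not tame.
\end{remark}

Since commands are linear and the assertion is convex, we may always pass to cones.

\begin{lemmarep}\label{lem:cones}
  Let $I$ be an invariant of $L$, and let $\overline{I}$ be the least closed convex cone that contains it.
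  Then $\overline{I}$ is an invariant cone.
  If $I$ is tame, so is $\overline{I}$.
  If $I$ is a finite union of polyhedra, or a subset of $\Z^d$ definable in Presburger arithmetic, then $\overline{I}$ is polyhedral.
\end{lemmarep}
\begin{proof}
  The sets $\{v \mid vA_a \in \overline{I}\}$ and $\{v \mid vy \geq 0\}$ are closed convex cones that contain $I$, so they contain $\overline{I}$.
  This shows that $\overline{I}$ is an invariant.
  By Carath\'eodory's theorem, $\overline{I}$ is the closure of the set of sums $\sum_{i=1}^{d} \lambda_i v_i$ with $\lambda_i \geq 0$ and $v_i \in I$, which is a first-order definition.

  The closure of a nonempty polyhedron is the sum of the convex hull of a finite set $V$ and the cone generated by a finite set $W$.
  The least closed convex cone that contains it is generated by $V \cup W$.
  A Presburger set is a finite union of sets $b + \N p_1 + \dots + \N p_r$~\cite{GS66}, and the least closed convex cone that contains such a set is generated by $b, p_1, \dots, p_r$.
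  For a finite union, collect all the generators.
\end{proof}

In particular, a loop is safe if and only if it has an invariant cone.
Multiplying the initial vector and the commands by positive numbers does not change the invariant cones.
We can therefore work with rational loops and clear denominators at the end.

\subsection{Uniformity}

The body of a loop is the block matrix $\bigl(\begin{smallmatrix} \sum_a aA_a & y \\ x & 0 \end{smallmatrix}\bigr)$, where the letters are noncommuting variables.
Its trace, obtained by feeding the first block back, is the formal series $\sum_w \beh{L}(w)\,w$.
The premise of the uniformity axiom then takes the following form.

\begin{definition}
  A \emph{simulation} from a loop $P = (p,(P_a),q)$ to a loop $L = (x,(A_a),y)$ is a matrix $U$ such that
  \[ pU = x, \qquad P_aU = UA_a \ \text{ for all } a \in \Sigma, \qquad q = Uy. \]
\end{definition}

Its conclusion is that $\beh{P} = \beh{L}$; indeed, $pP_wq = pP_wUy = pUA_wy = xA_wy$.
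Conversely, equal behaviours give a linear relation between states, along which invariants can be moved.

\begin{lemmarep}\label{lem:transport}
  Let $\beh{L} = \beh{L'}$.
  If $L'$ has a tame invariant, so does $L$.
  If $L'$ has a polyhedral invariant cone, so does $L$.
\end{lemmarep}
\begin{proof}
  Let $E$ be the set of pairs $(v,v')$ such that $vA_wy = v'A'_wy'$ for all words $w$.
  It is a linear subspace, it contains $(x,x')$, and it is preserved by $(v,v') \mapsto (vA_a,v'A'_a)$.
  If $I'$ is an invariant of $L'$, then
  \[ I = \{v \mid (v,v') \in E \text{ for some } v' \in I'\} \]
  is an invariant of $L$.
  It is a projection of $E \cap (\R^d \times I')$, so it is tame if $I'$ is tame, and a polyhedral cone if $I'$ is one.
\end{proof}

Polyhedral invariants are simulations from positive loops.

\begin{propositionrep}[Heller~\cite{Hel65}, Fliess~\cite{Fli75}]\label{prop:heller}
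  A loop $L$ has a polyhedral invariant cone if and only if $\beh{L}$ is $\Rp$-rational.
  If $L$ is an integer loop with a rational polyhedral invariant cone $K$, then there is a simulation to $L$ from a loop with entries in $\N$, all of whose rows lie in $K$.
  In particular, $\beh{L}$ is then $\N$-rational.
\end{propositionrep}
\begin{proof}
  Let the rows of $U$ generate an invariant cone $K$.
  The vector $x$ and the rows of each $UA_a$ lie in $K$.
  Hence $x = pU$ and $UA_a = P_aU$ for some nonnegative $p$ and $P_a$.
  The vector $q = Uy$ is nonnegative too.
  So $U$ is a simulation from the positive loop $(p,(P_a),q)$.

  If $L$ is integer and $K$ is rational, the monoid $K \cap \Z^d$ is finitely generated by Gordan's lemma.
  It contains $x$ and is preserved by the commands.
  Taking its generators as the rows of $U$, we can choose $p$ and $P_a$ over $\N$, and $q$ has entries in $\N$.

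  Conversely, a positive loop has the nonnegative orthant as an invariant cone, and Lemma~\ref{lem:transport} applies.
\end{proof}

Replacing the orthant by the cone of positive semidefinite matrices gives a more general kind of realisation~\cite{MW16}.

\begin{definition}
  A \emph{quantum model} of dimension $n$ for a series $f$ consists of positive semidefinite $n \times n$ matrices $\rho$ and $E$, and completely positive maps $\Phi_a$, such that
  \[ f(a_1 \cdots a_k) = \tr\bigl(E\, \Phi_{a_k}(\cdots \Phi_{a_1}(\rho) \cdots)\bigr). \]
\end{definition}

\begin{remark}\label{rem:quantum}
  A positive loop gives a quantum model with diagonal matrices.
  A quantum model is a loop on the real vector space of Hermitian matrices, and the positive semidefinite cone is a semialgebraic invariant of this loop.
  By Lemma~\ref{lem:transport}, every loop whose behaviour has a quantum model has a tame invariant.
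\end{remark}

\subsection{Products of loops}

\begin{example}
  Consider the loop of dimension one that starts at $1$ and has the commands $v \leftarrow v$ and $v \leftarrow -v$.
  The two cases $v = 1$ and $v = -1$ prove that $v$ is never zero, but no convex set does.
  Two copies in lockstep reach the pairs $(1,1)$ and $(-1,-1)$.
  Both pairs have the same tensor product, $1$.
\end{example}

The \emph{product} of a loop with itself is $L \otimes L = (x \otimes x, (A_a \otimes A_a), y \otimes y)$, where $\otimes$ is the Kronecker product.
Its behaviour is the pointwise square of $\beh{L}$.

\begin{definition}
  A \emph{case invariant} of a loop is a finite family of rational polytopes, called \emph{cells}, such that the initial vector lies in a cell and every command maps every cell into a cell.
  It has \emph{margin} $\delta > 0$ if, on each cell, either $vy \geq \delta$ throughout or $vy \leq -\delta$ throughout.
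\end{definition}

The tensor product distributes over the cases, and a run in lockstep visits only the diagonal ones.
The next result is thus a linear form of the lockstep rule for loops in relational Hoare logic~\cite{BDRS25}.

\begin{propositionrep}\label{prop:diagonal}
  If $L$ has a case invariant with margin $\delta$, then $L \otimes L$ has an invariant that is a rational polytope, on which the output is at least $\delta^2$.
\end{propositionrep}
\begin{proof}
  Define
  \[ \mathsf{D} = \conv\{v \otimes v' \mid v \text{ and } v' \text{ lie in a common cell}\}. \]
  By bilinearity, we may restrict $v$ and $v'$ to vertices of the cell, so $\mathsf{D}$ is a rational polytope.
  It contains $x \otimes x$.
  If $v$ and $v'$ lie in a common cell, so do $vA_a$ and $v'A_a$.
  Hence $(v \otimes v')(A_a \otimes A_a) = vA_a \otimes v'A_a$ lies in $\mathsf{D}$.
  Finally, $(v \otimes v')(y \otimes y) = (vy)(v'y) \geq \delta^2$, because the two factors have the same sign and absolute value at least $\delta$.
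  Both properties extend to convex combinations.
\end{proof}

\section{Halting as a margin}\label{sec:margin}

We isolate a class of loops for which a margin on the reachable states always has a proof by cases.
We then encode Turing machines in this class.

\subsection{Convergent loops}

\begin{definition}
  A rational loop with states $(z,r) \in \R \times \R^k$ is \emph{convergent} if its commands have the form
  \[ (z,r) \mapsto (z + rb_a,\ rN_a), \qquad \text{where } \|rN_a\|_1 \leq \tfrac{1}{2}\|r\|_1 \text{ for all } r. \]
  There is no condition on the initial vector or on the output.
\end{definition}

After a long run of such a loop, all future states lie in a small polytope.

\begin{lemmarep}\label{lem:cells}
  Let $L$ be convergent and $\delta > 0$.
  If $|\beh{L}(w)| \geq 2\delta$ for all $w$, then $L$ has a case invariant with margin $\delta$.
  If $\beh{L}(w) \geq 2\delta$ for all $w$, then $L$ has an invariant that is a rational polytope.
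\end{lemmarep}
\begin{proof}
  Choose a rational $\kappa > 0$ with $|rb_a| \leq \frac{\kappa}{2}\|r\|_1$ for all $a$ and $r$.
  Consider the norm $\|(z,r)\| = |z| + \kappa\|r\|_1$.
  No command increases it:
  \[ |z + rb_a| + \kappa\|rN_a\|_1 \leq |z| + \tfrac{\kappa}{2}\|r\|_1 + \tfrac{\kappa}{2}\|r\|_1. \]
  Every command fixes every point $(z,0)$.
  So every command maps each closed ball centred at such a point into itself.

  Write $(z_w,r_w)$ for the state reached by $w$, and put $\varrho_n = \kappa\, 2^{-n}\|r_\varepsilon\|_1$, where $\varepsilon$ is the empty word.
  For $|w| = n$, let $B_w$ be the closed ball with centre $(z_w,0)$ and radius $\varrho_n$.
  It is a rational polytope, and it contains $(z_w,r_w)$.
  Fix $n$ so large that the output varies by at most $\delta$ on any ball of radius $\varrho_n$.

  Take as cells the singletons $\{(z_w,r_w)\}$ for $|w| < n$ and the balls $B_w$ for $|w| = n$.
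  They form a case invariant.
  On the cell of $w$, the output differs from $\beh{L}(w)$ by at most $\delta$, so the margin is $\delta$.
  If $\beh{L} \geq 2\delta$, the output is positive on all cells, and their convex hull is an invariant.
\end{proof}

\subsection{Loops from machines}

Fix a deterministic Turing machine $\M$ whose halting problem is $\Sigma^0_1$-complete.
Its tape is infinite to the right, its head never moves left from the first cell, and it halts when no transition applies.
We write a configuration as a word $\alpha\, q\, \beta\, \eoc$, where $q$ is the state and the head is on the first symbol of $\beta$.
The initial configuration on input $u$ is $c_u = q_0\, u\, \eoc$.
Let $\Gamma$ consist of the tape symbols, the states and the end marker $\eoc$.

We use the textbook reduction to Post's correspondence problem, in its infinite form~\cite{Ruo85}.
Let $T$ be the set of the following \emph{tiles} $t = (g(t),h(t))$:
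\[
\begin{array}{ll}
  (c,\ c) & \text{for $c$ a tape symbol or $\eoc$;}\\
  (q\,a,\ b\,q') & \text{if $\M$, in state $q$ reading $a$, writes $b$, enters $q'$ and moves right;}\\  (c\,q\,a,\ q'\,c\,b) & \text{if it does the same but moves left, for each tape symbol $c$;}\\
  (q\,\eoc,\ q\,\square\,\eoc) & \text{for each state $q$, where $\square$ is the blank.}
\end{array}
\]
Extend $g$ and $h$ to morphisms on finite and infinite words over $T$.

\begin{lemmarep}\label{lem:post}
  The equation $g(w) = c_u\,h(w)$ has no solution in $T^*$.
  It has a solution in $T^\omega$ if and only if $\M$ does not halt on $u$.
\end{lemmarep}
\begin{proof}
  The two sides of a tile contain equally many states, and $c_u$ contains one.
  This excludes finite solutions.

  Define the \emph{successor} of a configuration as follows.
  If the state stands immediately before $\eoc$, insert a blank between them.
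  Otherwise, perform one step of $\M$ if a transition applies, and leave the successor undefined if none does.
  The machine halts on $u$ if and only if the sequence $C_0 = c_u, C_1, \dots$ of successors is finite.

  Suppose that a configuration $C$ equals $g(w)$.
  The tile that covers the state is determined by $C$, and all other letters are covered by tiles $(c,c)$.
  So such a $w$ exists if and only if $C$ has a successor, and then $h(w)$ is that successor.

  If the sequence is infinite, choose $w_i$ with $g(w_i) = C_i$ and $h(w_i) = C_{i+1}$.
  Then $w_0w_1\cdots$ is a solution.
  Conversely, let $g(w) = C_0\,h(w)$ with $w$ infinite.
  The marker $\eoc$ occurs in a word $g(t)$ only as its last letter, so $w = w_0w'$ with $g(w_0) = C_0$.
  Hence $C_1$ exists and $g(w') = C_1\,h(w')$.
  By induction, every $C_i$ exists.
\end{proof}

Identify $\Gamma$ with the digits $1,\dots,k$, and let $B = k+2$.
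For a finite or infinite word $s$ over $\Gamma$, put $\val(s) = \sum_i s_iB^{-i}$.
The \emph{difference loop} $D_u = (x_u,(D_t)_{t \in T},y_D)$ has dimension three, and is defined by
\begin{align*}
  x_u &= \bigl(\val(c_u),\ B^{-|c_u|},\ 1\bigr), \qquad\qquad (z,r_1,r_2)\,y_D = z,\\
  (z,r_1,r_2)\,D_t &= \bigl(z + r_1\val(h(t)) - r_2\val(g(t)),\ \ r_1B^{-|h(t)|},\ \ r_2B^{-|g(t)|}\bigr).
\end{align*}

\begin{propositionrep}\label{prop:margin}
  The loop $D_u$ is convergent, and its behaviour never vanishes.
  Moreover, $\inf_{w \in T^*} |\beh{D_u}(w)| > 0$ if and only if $\M$ halts on $u$.
\end{propositionrep}
\begin{proof}
  The words $g(t)$ and $h(t)$ are nonempty, so the loop is convergent.
  Put $\Delta(w) = \val(c_u\,h(w)) - \val(g(w))$ for $w \in T^* \cup T^\omega$.
  By induction on a finite word $w$, the state reached by $w$ is
  $\bigl(\Delta(w),\ B^{-|c_uh(w)|},\ B^{-|g(w)|}\bigr)$.
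  So $\beh{D_u}$ is the restriction of $\Delta$ to $T^*$.

  The map $\val$ is injective.
  Indeed, pad finite words with zeros.
  If two words first differ in position $i$, that position contributes at least $B^{-i}$ to the difference of their values, and the later positions contribute at most $B^{-i}k/(k+1)$.
  Hence the zeros of $\Delta$ are the solutions of the equation in Lemma~\ref{lem:post}.

  If $w$ and $w'$ share a prefix of length $n$, then $|\Delta(w) - \Delta(w')| \leq 2B^{-n}$.
  So $\Delta$ is continuous on $T^* \cup T^\omega$ with the prefix metric.
  This space is compact and $T^*$ is dense in it.
  The infimum of $|\Delta|$ on $T^*$ is therefore positive if and only if $\Delta$ has no zero, and Lemma~\ref{lem:post} concludes the proof.
\end{proof}

\section{Hiding a loop behind a machine}\label{sec:main}

We now combine the product of the difference loop with an arbitrary safe payload.
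The polyhedral invariants of the combination depend on the machine, while its safety does not.

\subsection{The construction}

Let $G = (x_G,(G_b)_{b \in \Theta},y_G)$ be a safe integer loop of dimension $m$.
Choose a positive integer $C$ with $\|sG_b\|_1 \leq \frac{C}{2}\|s\|_1$ for all $s$ and $b$.

\begin{definition}\label{def:construction}
  The loop $L_u^G$ has the alphabet $T \sqcup \{\#\} \sqcup \Theta$ and states $(\zeta,c,e,s) \in \R^9 \times \R \times \R \times \R^m$.
  Its initial vector is $(x_u \otimes x_u,\ 1,\ 0,\ 0)$, and its output is $e + s\,y_G$.
  Its commands send $(\zeta,c,e,s)$ to
  \[
  \begin{array}{ll}
    \bigl(\zeta\,(D_t \otimes D_t),\ c,\ 0,\ 0\bigr) & \text{for } t \in T,\\[3pt]
    \bigl(0,\ 0,\ \zeta\,(y_D \otimes y_D),\ c\,x_G\bigr) & \text{for } \#,\\[3pt]
    \bigl(0,\ 0,\ e,\ s\,G_b/C\bigr) & \text{for } b \in \Theta.
  \end{array}
  \]
\end{definition}

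The loop first runs two copies of $D_u$ in lockstep.
The letter $\#$ stores the product of their outputs as the credit $e$ and starts the payload, which then runs at a discount.
The behaviour is
\begin{equation}\label{eq:behaviour}
  \beh{L_u^G}(w\,\#\,w') = \beh{D_u}(w)^2 + C^{-|w'|}\,\beh{G}(w')
  \qquad \text{for } w \in T^*,\ w' \in \Theta^*,
\end{equation}
and it is zero on all other words.
So $L_u^G$ is safe for every $u$, and its behaviour is not identically zero.
Only the initial vector depends on $u$.

\begin{theoremrep}\label{thm:transfer}
  Let $G$ be a safe integer loop.
  \begin{enumerate}
    \item If $\M$ halts on $u$, then $L_u^G$ has a rational polyhedral invariant cone.
    \item If $\M$ does not halt on $u$, and $K$ is an invariant cone of $L_u^G$, then $\{s \mid (0,0,0,s) \in K\}$ is an invariant cone of $G$.
  \end{enumerate}
\end{theoremrep}
\begin{proof}
  (1) By Proposition~\ref{prop:margin}, there is a rational $\delta > 0$ with $|\beh{D_u}| \geq 2\delta$.
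  By Lemma~\ref{lem:cells} and Proposition~\ref{prop:diagonal}, the loop $D_u \otimes D_u$ has an invariant rational polytope $\mathsf{D}$ such that $\zeta\,(y_D \otimes y_D) \geq \delta^2$ for all $\zeta \in \mathsf{D}$.

  Consider the loop with states $(e,s)$, initial vector $(\delta^2,x_G)$, commands $(e,s) \mapsto (e,sG_b/C)$ and output $e + s\,y_G$.
  It is convergent by the choice of $C$.
  Its behaviour is $\delta^2 + C^{-|w'|}\beh{G}(w')$, which is at least $\delta^2$ because $G$ is safe.
  By Lemma~\ref{lem:cells}, it has an invariant rational polytope $\mathsf{E}$.

  Let $K$ be the convex cone generated by the vectors
  \[ \text{(i) } (\zeta,1,0,0) \text{ for } \zeta \in \mathsf{D}, \qquad
     \text{(ii) } (0,0,e,s) \text{ for } (e,s) \in \mathsf{E}, \qquad
     \text{(iii) } (0,0,1,0). \]
  The vertices of $\mathsf{D}$ and $\mathsf{E}$ suffice, so $K$ is rational polyhedral.
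  It contains the initial vector.
  The output is $0$ on (i), nonnegative on (ii), and $1$ on (iii).
  It remains to check the commands on the generators.

  A tile sends (i) to (i), and sends (ii) and (iii) to zero.
  A letter of $\Theta$ sends (i) to zero, sends (ii) to (ii), and fixes (iii).
  The letter $\#$ sends (ii) and (iii) to zero.
  It sends $(\zeta,1,0,0)$ to
  \[ (0,0,\delta^2,x_G) + \bigl(\zeta\,(y_D \otimes y_D) - \delta^2\bigr)\,(0,0,1,0), \]
  which is a vector of type (ii) plus a nonnegative multiple of (iii).

  (2) Let $J = \{s \mid (0,0,0,s) \in K\}$, which is a closed convex cone.
  By Proposition~\ref{prop:margin}, there are words $w_n \in T^*$ with $\beh{D_u}(w_n) \to 0$.
  The state reached by $w_n\#$ is $(0,0,\beh{D_u}(w_n)^2,x_G)$, and it lies in $K$.
  Since $K$ is closed, $x_G \in J$.
  If $s \in J$, the command $b$ gives $sG_b/C \in J$, and so $sG_b \in J$.
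  Finally, the output at $(0,0,0,s)$ is $s\,y_G$, which is therefore nonnegative on $J$.
\end{proof}

\subsection{Two payloads}

Let $G^0$ and $G^1$ be the loop of Example~\ref{ex:counter} with the outputs $s_2$ and $s_2 - s_1$, respectively.
Both are safe, and we can take $C = 9$ for both.

\begin{lemmarep}\label{lem:payloads}
  The loop $G^0$ has no polyhedral invariant cone.
  The loop $G^1$ has no tame invariant.
\end{lemmarep}
\begin{proof}
  For every $j \in \Z$, some sequence of commands acts as
  \[ (1,s_1,s_2) \mapsto (1,\ s_1 + j,\ s_2 + 2js_1 + j^2). \]
  In particular, every invariant contains $(1,n,n^2)$ for all $n \in \Z$.

  Let $J$ be a polyhedral invariant cone of $G^0$, defined by finitely many inequalities $\alpha s_0 + \beta s_1 + \gamma s_2 \geq 0$.
  Each of them holds at all points $(1,n,n^2)$.
  So either $\gamma > 0$, or $\beta = \gamma = 0$ and $\alpha \geq 0$.
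  Choose $\kappa \geq (|\alpha| + |\beta|)/\gamma$ for all the inequalities with $\gamma > 0$.
  Then $(1,n,\kappa n) \in J$ for all $n \geq 1$.
  Taking $j = -n$ gives $(1,0,\kappa n - n^2) \in J$.
  Its output is negative for $n > \kappa$, a contradiction.

  Let $J$ be an invariant of $G^1$, and let $S = \{\xi \in \R \mid (1,\xi,\xi^2) \in J\}$.
  This set contains $\Z$ and is closed under integer translations.
  It contains no $\xi \in (0,1)$, because the output $\xi^2 - \xi$ would be negative.
  Hence $S = \Z$, and $J$ is not tame.
\end{proof}

\subsection{The main theorem}

Two commands are enough, by a standard encoding in which one letter selects a command and the other executes it.
For a loop $L = (x,(A_i)_{0 \leq i < \ell},y)$, let $\widehat{L}$ be the loop over $\{0,1\}$ with states $(v_0,\dots,v_{\ell-1})$, initial vector $(x,0,\dots,0)$, output $v_0y$, and commands
\begin{align*}
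  (v_0,\dots,v_{\ell-1})\,\widehat{A}_1 &= (0,v_0,\dots,v_{\ell-2}), &
  (v_0,\dots,v_{\ell-1})\,\widehat{A}_0 &= \bigl(\textstyle\sum_i v_iA_i,\,0,\dots,0\bigr).
\end{align*}

\begin{lemmarep}\label{lem:binary}
  If $K$ is an invariant cone of $L$, then $K^\ell$ is an invariant cone of $\widehat{L}$.
  If $I$ is an invariant of $\widehat{L}$, then $\{v \mid (v,0,\dots,0) \in I\}$ is an invariant of $L$.
\end{lemmarep}
\begin{proof}
  The first claim holds because $K$ contains $0$ and is closed under sums.
  For the second, the word $1^i0$ sends $(v,0,\dots,0)$ to $(vA_i,0,\dots,0)$.
\end{proof}

\begin{theoremrep}\label{thm:main}
  There is a computable family of safe integer loops $L_u$ over two letters, which differ only in their initial vectors, with the following properties.
  \begin{enumerate}
    \item If $\M$ halts on $u$, then $L_u$ has a rational polyhedral invariant cone, and $\beh{L_u}$ is $\N$-rational.
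    \item If $\M$ does not halt on $u$, then $L_u$ has no tame invariant. In particular, $\beh{L_u}$ is not $\Rp$-rational and has no quantum model.
  \end{enumerate}
  Over a fixed larger alphabet, there is such a family in dimension $14$.
\end{theoremrep}
\begin{proof}
  Take $L_u^{G^1}$, which has dimension $9+1+1+3 = 14$.
  Multiply its commands by a common denominator, and its initial vector by $B^{2|c_u|}$.
  This gives a safe integer loop with the same invariant cones.

  If $\M$ halts on $u$, Theorem~\ref{thm:transfer}(1) gives a rational polyhedral invariant cone.
  Suppose that $\M$ does not halt on $u$ and that there is a tame invariant.
  Lemma~\ref{lem:cones} gives a tame invariant cone, and Theorem~\ref{thm:transfer}(2) then gives a tame invariant of $G^1$.
  This contradicts Lemma~\ref{lem:payloads}.

  By Lemma~\ref{lem:binary}, safety and both conclusions about invariants pass to the encoding over two letters.
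  The claims about behaviours follow from Proposition~\ref{prop:heller} and Remark~\ref{rem:quantum}.
\end{proof}

The other payload gives instances that always have a small quantum model.

\begin{propositionrep}\label{prop:quantum-family}
  The series $\beh{L_u^{G^0}}$ has a quantum model of dimension $7$ with rational entries, computable from $u$.
  It is $\Rp$-rational if and only if $\M$ halts on $u$.
\end{propositionrep}
\begin{proof}
  The second claim follows from Theorem~\ref{thm:transfer}, Lemma~\ref{lem:payloads} and Proposition~\ref{prop:heller}.

  For the first, consider vectors $(v,c,e,s_0,s_1) \in \R^3 \times \R^4$.
  Let $\xi = (x_u,1,0,0,0)$, and let the matrices $F_a$ send $(v,c,e,s_0,s_1)$ to
  \[ (vD_t,\,c,\,0,\,0,\,0), \qquad (0,\,0,\,v\,y_D,\,c,\,0), \qquad \bigl(0,\,0,\,e,\,s_0/3,\,(s_1 \pm s_0)/3\bigr) \]
  for $a = t \in T$, for $a = \#$ and for $a = \pm$, respectively.
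  After a word $w\#w'$ with $w \in T^*$ and $w' \in \{+,-\}^*$, we have $e = \beh{D_u}(w)$ and $s_1 = 3^{-|w'|}n$, where $n$ is the value of the counter after $w'$.
  After any other word, $e = s_1 = 0$.
  By~\eqref{eq:behaviour} with $C = 9$, the behaviour is $e^2 + s_1^2$ in all cases.
  So we can take $\rho = \xi^{\mathsf T}\xi$ and $\Phi_a(\sigma) = F_a^{\mathsf T}\sigma F_a$, with $E$ the diagonal projection onto the coordinates $e$ and $s_1$.
\end{proof}

\section{Undecidable problems}\label{sec:consequences}

We now return to the questions of the introduction.
Each problem below has a promise on its input, such as safety, and all our instances satisfy it.
We call a problem \emph{$\Sigma^0_1$-complete} if it is semidecidable and the halting problem reduces to it through such instances.

\begin{remark}[Bounded search]\label{rem:search}
  Two loops of dimensions $d$ and $d'$ have the same behaviour as soon as they agree on the words of length less than $d + d'$~\cite{BR11}.
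  So, for a rational loop $L$ and a number $n$, the existence of a positive loop or of a quantum model of dimension $n$ for $\beh{L}$ is a sentence of the theory of the reals.
  It is decidable by Tarski's theorem~\cite{Tar51}.
  Hence the existence of such a realisation in some dimension is semidecidable.
\end{remark}

\subsection{Polyhedral invariants}

\begin{corollaryrep}\label{cor:invariants}
  Let $\mathcal{C}$ be any class of tame sets that contains the rational polyhedral cones.
  It is undecidable whether a safe program of shape~\eqref{eq:program} has an invariant in $\mathcal{C}$, even for fixed $A_0$, $A_1$ and $y$.
  For the class of convex polyhedra, the problem is $\Sigma^0_1$-complete.
\end{corollaryrep}
\begin{proof}
  By Theorem~\ref{thm:main}, the loop $L_u$ has an invariant in $\mathcal{C}$ if and only if $\M$ halts on $u$.
  By Lemma~\ref{lem:cones} and Proposition~\ref{prop:heller}, a loop has a polyhedral invariant if and only if its behaviour is $\Rp$-rational.
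  This is semidecidable by Remark~\ref{rem:search}.
\end{proof}

This answers Monniaux's question, for closed or arbitrary polyhedra and for rational or real coefficients.
Undecidability passes to every larger class of linear programs, with any number of control locations and linear guards.
The corollary also covers finite unions of polyhedra, spectrahedra and semialgebraic sets.

\begin{remark}[Integer and rational variables]
  One may ask only that the integer points, or the rational points, of a rational polyhedron form an invariant.
  The answer for $L_u$ is the same.
  The integer points form a Presburger set, and the rational points are dense in the polyhedron.
  In both cases, Lemma~\ref{lem:cones} gives a polyhedral invariant cone.
\end{remark}

\begin{remark}[Avoiding a point]
  In~\cite{FLOOPW19}, an invariant has to avoid a single point.
  Convex polyhedral invariants are undecidable in this format too.
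  Add to $L_u$ a coordinate $\tau$, initially zero and unchanged by the old commands.
  Add the commands $(v,\tau) \mapsto (0,vy)$ and $(v,\tau) \mapsto (v,2\tau)$, and ask to avoid $(0,-1)$.

  If $K$ is an invariant cone of $L_u$, then $K \times \Rp$ avoids this point and is preserved by all commands.
  Conversely, let $I$ be a convex set that contains the initial state, is preserved by all commands, and avoids the point.
  It contains $(0,0)$, by applying the first new command twice.
  If it contained $(v,\tau)$ with $vy < 0$, it would contain $(0,2^jvy)$ for all $j$, and then $(0,-1)$ by convexity.
  So the projection of $I$ is an invariant of $L_u$.
\end{remark}

\subsection{Series with nonnegative weights}

\begin{corollaryrep}\label{cor:series}
  Given a $\Z$-rational series over two letters with nonnegative coefficients, it is $\Sigma^0_1$-complete to decide whether it is $\N$-rational, and whether it is $\Rp$-rational.
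  No computable function of the size of the input bounds the least dimension of such a realisation, when one exists.
\end{corollaryrep}
\begin{proof}
  Hardness is Theorem~\ref{thm:main}.
  Semidecidability follows from Remark~\ref{rem:search} for $\Rp$, and from enumerating loops with entries in $\N$ and testing equivalence for $\N$.
  With a computable bound on the dimension, in either case, Remark~\ref{rem:search} would decide whether $\beh{L_u}$ is $\Rp$-rational, and hence whether $\M$ halts on $u$.
\end{proof}

The number of letters is optimal, since $\N$-rationality is decidable over one letter~\cite{Soi76,SS78}.

\subsection{Hidden Markov processes}

\begin{definition}
  A \emph{stationary process} is a nonnegative series $\pi$ such that $\pi(\varepsilon) = 1$ and $\sum_a \pi(wa) = \pi(w) = \sum_a \pi(aw)$ for all words $w$.
  A loop is \emph{balanced} if $xy = 1$, $x\sum_a A_a = x$ and $\sum_a A_a\,y = y$.
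  A process is \emph{hidden Markov} if it is the behaviour of a balanced positive loop whose output vector has all entries equal to one.
\end{definition}

In the last case, $\sum_a A_a$ is a stochastic matrix with stationary distribution $x$, and $(A_a)_{ij}$ is the probability of moving from $i$ to $j$ while emitting $a$.
The behaviour of any safe balanced loop is a stationary process, said to be of \emph{finite rank}.
The normalisation in the definition is no restriction.

\begin{lemmarep}\label{lem:hmm}
  A stationary process is hidden Markov if and only if it is $\Rp$-rational.
\end{lemmarep}
\begin{proof}
  Let $\pi = \beh{(p,(P_a),q)}$ for a positive loop.
  Delete the coordinates that lie on no path of nonzero weight from the support of $p$ to the support of $q$.
  Put $P = \sum_a P_a$.
  For any remaining $i$ and $j$, there are words $w'$ and $w''$ with $(pP_{w'})_i > 0$ and $(P_{w''}q)_j > 0$.
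  For all $n$,
  \[ (pP_{w'})_i\,(P^n)_{ij}\,(P_{w''}q)_j \;\leq\; \sum_{|w| = n} \pi(w'ww'') \;\leq\; 1. \]
  So the powers of $P$ are bounded.
  Their Ces\`aro means have a limit point $\Pi \geq 0$, which satisfies $P\Pi = \Pi P = \Pi$.
  By stationarity, $pP^nP_wP^{n'}q = \pi(w)$ for all $n$ and $n'$.
  Hence $(p\Pi,(P_a),\Pi q)$ is a balanced positive loop with behaviour $\pi$.

  Put $q' = \Pi q$.
  If $q'_i = 0$ and $P_{ij} > 0$, then $q'_j = 0$, because $Pq' = q'$.
  So deleting the coordinates where $q'$ vanishes preserves both balance and behaviour.
  Conjugating by $\diag(q')$ then makes the output vector all ones.
  The converse is immediate.
\end{proof}

To turn a series into a process, we restart the loop repeatedly.

\begin{lemmarep}\label{lem:renewal}
  From a safe rational loop $L$ with nonzero behaviour, one can compute a safe balanced rational loop $L^\circ$ with the same dimension, one more letter, and the same invariant cones.
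  If $L$ is a quantum model, so is $L^\circ$.
\end{lemmarep}
\begin{proof}
  Let $A = \sum_a A_a$.
  Choose a rational $\lambda > 0$ with $\lambda\sum_a \|A_a\| < 1$ for an operator norm.
  Then $S = (\mathrm{id} - \lambda A)^{-1} = \sum_w \lambda^{|w|}A_w$ is a rational matrix.
  The numbers $Z = xSy$ and $N = xS^2y$ are positive, because $\beh{L}$ is nonnegative and nonzero.
  Define $L^\circ$, with a new letter $\reset$, by
  \[ x^\circ = xS/N, \qquad A^\circ_a = \lambda A_a, \qquad A^\circ_{\reset} = yx/Z, \qquad y^\circ = Sy. \]
  It is balanced: $x^\circ y^\circ = 1$, and
  \[ xS(\lambda A + yx/Z) = x(S - \mathrm{id}) + x = xS, \qquad (\lambda A + yx/Z)Sy = (S - \mathrm{id})y + y = Sy. \]

  Let $K$ be an invariant cone of $L$.
  It contains $x^\circ$, which is a convergent nonnegative combination of reachable states.
  For $v \in K$, we have $vA^\circ_a \in K$, $vA^\circ_{\reset} = (vy/Z)\,x \in K$, and $vy^\circ = \sum_w \lambda^{|w|}vA_wy \geq 0$.
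  So $K$ is an invariant cone of $L^\circ$.
  In particular, $L^\circ$ is safe.

  Conversely, let $K$ be an invariant cone of $L^\circ$.
  It contains $x = N\,x^\circ A^\circ_{\reset}$ and is preserved by each $A_a$.
  For $v \in K$, we have $vy = vA^\circ_{\reset}\,y^\circ \geq 0$.
  So $K$ is an invariant cone of $L$.

  If $L$ is a quantum model $(\rho,(\Phi_a),E)$, then $x^\circ$ and $y^\circ$ are convergent sums of positive semidefinite matrices.
  The new command is $\sigma \mapsto \tr(E\sigma)\rho/Z$, which is completely positive.
\end{proof}

\begin{theoremrep}\label{thm:processes}
  Given a safe balanced rational loop, it is $\Sigma^0_1$-complete to decide whether its behaviour is hidden Markov, and whether it has a quantum model.
  This holds over two letters in a fixed dimension, and over a fixed alphabet in dimension $14$.
  The first problem remains $\Sigma^0_1$-complete for processes given by a rational quantum model of dimension $7$.
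\end{theoremrep}
\begin{proof}
  Both problems are semidecidable, by Lemma~\ref{lem:hmm} and Remark~\ref{rem:search}.

  Let $L$ be the result of applying Lemma~\ref{lem:renewal} to $L_u^{G^1}$.
  If $\M$ halts on $u$, then $L$ has a polyhedral invariant cone.
  Its behaviour is then hidden Markov, by Proposition~\ref{prop:heller} and Lemma~\ref{lem:hmm}, and so has a quantum model.
  If $\M$ does not halt on $u$, then $L$ has no tame invariant cone, and so no tame invariant by Lemma~\ref{lem:cones}.
  Its behaviour has no quantum model and is not hidden Markov, by Remark~\ref{rem:quantum}.
  This proves the claim in dimension $14$.

  For two letters, write $L = (x,(A_i)_{0 \leq i < \ell},y)$ and put $y_i = \sum_{j \geq i} A_jy$, so that $y_0 = y$ and $y_\ell = 0$.
  Let $L'$ have the commands of $\widehat{L}$, the output $\sum_i v_iy_i$, and the initial vector $(x,\dots,x)/N'$, where $N' = \sum_i xy_i \geq 1$.
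  The sum of the two commands sends $(v_0,\dots,v_{\ell-1})$ to $(\sum_i v_iA_i,\,v_0,\dots,v_{\ell-2})$.
  It fixes the initial vector.
  It preserves the output because $A_iy + y_{i+1} = y_i$.
  So $L'$ is balanced.

  If $K$ is an invariant cone of $L$, then $K^\ell$ is an invariant cone of $L'$, because $vy_i \geq 0$ for $v \in K$.
  In particular, $L'$ is safe.
  If $K'$ is an invariant cone of $L'$, it contains $(x,\dots,x)\widehat{A}_0 = (x,0,\dots,0)$.
  Then $\{v \mid (v,0,\dots,0) \in K'\}$ is an invariant cone of $L$, as in Lemma~\ref{lem:binary}.
  So the argument above applies to $L'$ as well.

  For the last claim, apply Lemma~\ref{lem:renewal} to the quantum model of Proposition~\ref{prop:quantum-family}.
  By Proposition~\ref{prop:heller}, the resulting quantum model has a polyhedral invariant cone if and only if $\M$ halts on $u$.
  Lemma~\ref{lem:hmm} concludes the proof.
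\end{proof}

As in Corollary~\ref{cor:series}, it follows that the number of hidden states needed to reproduce a quantum model of dimension $7$, when it is finite, is not bounded by any computable function of the size of that model.

\subsection{Proofs by posetal uniformity}

Our last application concerns the proof principle of posetal uniformity.
For positive loops, the two posetal uniformity axioms of~\cite{BDRS25} become the forward and backward simulations of~\cite{UH17}.

\begin{definition}
  Let $P = (p,(P_a),q)$ and $Q = (p',(Q_a),q')$ be positive loops.
  A \emph{forward step} from $P$ to $Q$ is a nonnegative matrix $U$ that satisfies the first line below, and a \emph{backward step} is a nonnegative matrix $V$ that satisfies the second.
  \begin{align*}
    pU &\leq p', & P_aU &\leq UQ_a, & q &\leq Uq', \\
    p &\leq p'V, & VP_a &\leq Q_aV, & Vq &\leq q'.
  \end{align*}
  We write $P \preceq Q$ if a finite chain of such steps, through positive loops of any dimensions, leads from $P$ to $Q$.
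\end{definition}

\begin{lemmarep}\label{lem:steps}
  If $P \preceq Q$, then $\beh{Q} - \beh{P}$ is $\Rp$-rational.
  If $P$ and $Q$ have entries in $\N$ and $\beh{Q} - \beh{P}$ is $\N$-rational, then $P \preceq Q$.
\end{lemmarep}
\begin{proof}
  For a forward step $U$, consider the positive loop with states $(v,v')$, initial vector $(p,\ p' - pU)$, output $v(Uq' - q) + v'q'$, and commands
  \[ (v,v') \mapsto \bigl(vP_a,\ v(UQ_a - P_aU) + v'Q_a\bigr). \]
  By induction on $w$, the state reached by $w$ satisfies $v = pP_w$ and $vU + v' = p'Q_w$.
  So the behaviour is $\beh{Q} - \beh{P}$.
  A backward step becomes a forward step when all matrices are transposed, which reverses words.
  Finally, $\Rp$-rational series are closed under sums.

  For the second claim, we follow~\cite{BLS06}.
  Let $\beh{Q} - \beh{P} = \beh{R}$, where $R$ has entries in $\N$, and let $P'$ be the direct sum of $P$ and $R$.
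  The inclusion of the first summand is a forward step from $P$ to $P'$, and $\beh{P'} = \beh{Q}$.

  Run $P'$ and $Q$ side by side, with the output of $Q$.
  Consider the pairs of nonnegative states that give the same outputs, in $P'$ and in $Q$, after every word.
  They form a rational polyhedral invariant cone of this loop, being the intersection of an orthant with a rational subspace.
  Proposition~\ref{prop:heller} gives a positive loop $S$ and a simulation $(V\ \ U)$ from $S$, with rows in this cone.
  Then $V$ and $U$ are nonnegative simulations from $S$ to $P'$ and to $Q$, respectively.
  So $V$ is a backward step from $P'$ to $S$, and $U$ is a forward step from $S$ to $Q$.
\end{proof}

\begin{theoremrep}\label{thm:posetal}
  Given two loops $P$ and $Q$ over two letters, with entries in $\N$ and with $\beh{P} \leq \beh{Q}$, it is undecidable whether $P \preceq Q$.
\end{theoremrep}
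\begin{proof}
  Split each vector and matrix of $L_u = (x,(A_a),y)$ into its positive and negative parts.
  Let $P$ and $Q$ both have the initial vector $(x^+,x^-)$ and the commands $\bigl(\begin{smallmatrix} A_a^+ & A_a^- \\ A_a^- & A_a^+ \end{smallmatrix}\bigr)$.
  The state $(v,v')$ reached by $w$ satisfies $v - v' = xA_w$.
  Give $Q$ the output $vy^+ + v'y^-$, and $P$ the output $vy^- + v'y^+$.
  Then $\beh{Q} - \beh{P} = \beh{L_u} \geq 0$.
  By Theorem~\ref{thm:main} and Lemma~\ref{lem:steps}, $P \preceq Q$ if and only if $\M$ halts on $u$.
\end{proof}

\section{Conclusions and future work}

Uniformity identifies polyhedral invariants with positive realisations, and the lockstep product turns proofs by cases into convex ones (Section~\ref{sec:loops}).
Together with an encoding of halting as a margin (Section~\ref{sec:margin}), they give one family of safe loops that have either a rational polyhedral invariant or no tame invariant at all (Section~\ref{sec:main}).
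Undecidability follows for polyhedral invariants, for $\N$-rationality, and for classical and quantum realisations (Section~\ref{sec:consequences}).

\paragraph{Small dimension}
We have not tried to minimise the dimension $14$, and our bound for two commands depends on the size of a universal machine.
The least dimension in which these problems are undecidable remains to be found.

\paragraph{Restricted commands}
The construction uses commands that contract exponentially, do not commute, and are not invertible.
It says nothing about loops whose commands commute or are all invertible.
It also leaves open $\N$-rationality for integer series of polynomial growth, where the commutative case is decidable~\cite{Lop25}.

\end{document}
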